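\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title[Acceleration and critical regularity]{Acceleration and the critical regularity of the Lyapunov exponent}
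\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lyapunov exponent of one-frequency $\SL(2,\R)$ cocycles is continuous in the analytic topology, whereas by the Bochi--Ma\~n\'e theorem it can be destroyed by a $C^0$-small perturbation unless the cocycle is uniformly hyperbolic. We locate the transition at every analytic cocycle with positive exponent, for all frequencies of Roth type and hence for almost every frequency. If the cocycle has acceleration $\omega$ and degree $d$, the critical regularity is
\[
m=\min\{2\omega,\ 2(\omega-|d|)+1\}.
\]
For $r>m$, the exponent is continuous at the cocycle in the $C^r$ topology. For $r<m$, the cocycle is a $C^r$ limit of cocycles whose exponents tend to zero. The values $m=0$ and $m=1$ correspond to uniform hyperbolicity and premonotonicity, so the theorem extends the real-variable descriptions of minimal acceleration due to Avila and to Xia and Xu to every value of the acceleration. For Schr\"odinger cocycles the threshold is $2\omega$, and only the potential needs to be perturbed.
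\end{abstract}

\maketitle

\section{Introduction}

Fix an irrational number $\alpha$ and write $\T=\R/\Z$. A continuous map $A:\T\to\SL(2,\R)$ generates a cocycle over the rotation by $\alpha$, with iterates and Lyapunov exponent
\[
A_n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad
L(A)=\inf_{n\ge1}\frac1n\int_\T\log\|A_n(x)\|\,dx .
\]
In particular, $L$ is upper semicontinuous. When $A$ is analytic, let $L(A,y)$ be the exponent of $A(\cdot+iy)$. This is an even convex function of $y$, and we denote its right derivative by $2\pi\omega(A,y)$. The integer $\omega=\omega(A,0)$ is Avila's acceleration \cite{Av15}. Let $d$ be the topological degree of $A$, normalized so that $x\mapsto e^{2\pi xJ}$ has degree one, where $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

Xia and Xu \cite{XX26} proved that $\omega\ge|d|$. For $d\ne0$, they showed that equality holds exactly when the cocycle is premonotonic in the sense of Avila and Krikorian \cite{AK15}: after a conjugacy, some iterate turns every direction with nonzero speed as $x$ increases. For $d=0$ and $L(A)>0$, equality is equivalent to uniform hyperbolicity \cite{Av15}. Thus the smallest value of the acceleration can be recognized on the real circle, by a $C^0$-open condition in degree zero and by a $C^1$-open condition otherwise. We ask what the other values mean for the real dynamics.

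The answer comes from the continuity problem for $L$. In the analytic topology, $L$ is continuous \cite{BJ02,JKS09}. In the $C^0$ topology, every cocycle that is not uniformly hyperbolic is a limit of cocycles with zero exponent \cite{Bo02}. Between these extremes, Wang and You \cite{WY13,WY15} constructed smooth cocycles at which $L$ is discontinuous in $C^r$, and showed that positivity of $L$ is not an open condition. Gevrey examples followed in \cite{GWYZ21,LTY25,XZ26}. These examples are purpose-built, with large norm and degenerate critical points. In the other direction, $L$ is stable at premonotonic cocycles \cite{AK15}, and Wang and Zhang \cite{WZ15} proved positivity and continuity for $C^2$ cosine-type potentials at large coupling. These results do not decide how many derivatives are needed to protect the exponent of a given cocycle.

\begin{definition}
The frequency $\alpha$ is of \emph{Roth type} if $\inf_{k\ge1}k^{1+\eps}\|k\alpha\|_\T>0$ for every $\eps>0$, where $\|\cdot\|_\T$ is the distance to $\Z$.
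\end{definition}

This class has full Lebesgue measure and contains all numbers of bounded type and all algebraic irrationals. For noninteger $r$, we write $C^r$ for the usual H\"older class.

\begin{theorem}\label{thm:main}
Let $\alpha$ be of Roth type, and let $A\in C^\omega(\T,\SL(2,\R))$ have $L(A)>0$, acceleration $\omega$, and degree $d$. Set
\begin{equation}\label{eq:m}
m=\begin{cases}2\omega,&d=0,\\ 2(\omega-|d|)+1,&d\ne0.\end{cases}
\end{equation}
\begin{enumerate}
\item If $r>m$, there is $C>0$ such that
\[
L(\widetilde A)\ge L(A)-C\|\widetilde A-A\|_{C^r}
\]
for all $\widetilde A\in C^r(\T,\SL(2,\R))$ sufficiently close to $A$. In particular, $L$ is continuous at $A$, and positive near $A$, in the $C^r$ topology.
\item If $0\le r<m$, there are analytic cocycles $A^{(k)}$ with $A^{(k)}\to A$ in $C^r$ and $L(A^{(k)})\to0$.
\end{enumerate}
\end{theorem}

No largeness or genericity is assumed. Since $m$ and $d$ determine $\omega$, the theorem gives a definition of the acceleration in the positive-exponent regime that involves no complexification. Combining it with \cite[Theorem~6]{Av15} and \cite[Theorem~1.2]{XX26} identifies premonotonicity as the property that joins uniform hyperbolicity in the Bochi--Ma\~n\'e alternative once the first derivative is controlled.

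\begin{corollary}\label{cor:bm}
Let $\alpha$ be of Roth type and let $A$ be analytic with $L(A)>0$. For $0<r<1$, the exponent is $C^r$-continuous at $A$ if and only if $A$ is uniformly hyperbolic. For $1<r<2$, and also for $2\le r<3$ if $d\ne0$, it is $C^r$-continuous at $A$ if and only if $A$ is uniformly hyperbolic or premonotonic.
\end{corollary}

For a potential $V:\T\to\R$ and $E\in\R$, let $L_V(E)$ be the exponent of the Schr\"odinger cocycle $S(E-V)$, where $S(t)=\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$.

\begin{corollary}\label{cor:schr}
Let $\alpha$ be of Roth type, let $V$ be analytic, and suppose that $L_V(E)>0$ and that $S(E-V)$ has acceleration $\omega$. If $r>2\omega$, then $(\widetilde V,\widetilde E)\mapsto L_{\widetilde V}(\widetilde E)$ is continuous at $(V,E)$ on $C^r(\T,\R)\times\R$. If $0\le r<2\omega$, there are trigonometric polynomials $V_k\to V$ in $C^r$ with $L_{V_k}(E)\to0$.
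\end{corollary}

For example, $2\lambda\cos(2\pi Nx)$ with $\lambda>1$ has exponent $\log\lambda$ and acceleration $N$ on its spectrum \cite{Av15}. For $r>2N$, all potentials $C^r$-close to it therefore have positive exponent at every energy. For $r<2N$, the exponent can be made arbitrarily small at any prescribed spectral energy, however large $\lambda$ is.

The proof also gives a geometric meaning to $\omega$. Avila \cite{Av15} suggested a relation between the acceleration and the number of critical points in the sense of Young \cite{Yo97}, that is, of tangencies between stable and unstable directions. Liang, Wang, and Xu \cite{LWX26} developed this viewpoint near pullbacks of almost Mathieu potentials; see also \cite{LWWZ26}. In the setting of Theorem~\ref{thm:main}, we show that at suitable arbitrarily fine scales there are exactly $2\omega$ tangencies, and that their signs add up to $2d$ (Propositions~\ref{prop:count} and~\ref{prop:unfold}). The number $2\omega$ also governs the H\"older regularity of the integrated density of states \cite{GS08,HS26}. Ye and You \cite{YY26} recently showed that the exponent $1/(2\omega)$ there is sharp, by constructing a special potential for each $\omega$. Part~(2) of the theorem requires a degeneracy of the maximal order near \emph{every} cocycle.

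\subsection*{Main ideas of the proof}
A tangency of order $m$ is modeled by the angle function $x^m$. It can be flattened on a short interval by a $C^r$-small perturbation exactly when $r<m$, and at height $y$ it has size at least $y^m$.

For part~(1), we prove that the Green's function at height $y$ is $O(y^{-m-\eps})$. As in the work of Goldstein and Schlag \cite{GS08} and Han and Schlag \cite{HS26}, a determinant of length $M$ has about $2\omega M$ zeros, and averaging over translates leaves $2\omega$ of them near a given point. This settles degree zero. In nonzero degree we use the Cayley entry from \cite{XX26}, for which only $\kappa=\omega-|d|$ of these zeros lie on one side of the real circle. We remove them by a factor of order $2\kappa$ that is nonnegative on the circle, in analogy with the factorization of generalized Nevanlinna functions \cite{DLLS00}. What remains has nonnegative real part on the circle and costs a single power of $y$. This estimate survives an induction over analytic approximations of a $C^r$ cocycle on shrinking strips. Such approximations are classical in KAM theory, and were applied to Lyapunov exponents in \cite{Kl05}.

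For part~(2), we unfold the $2\omega$ tangencies into transversal crossings and move them onto one orbit. The interaction along the orbit merges a tangency of order $k$ with a crossing into a tangency of order $k+1$, provided that their signs are opposite when $k$ is odd. The supply of signs allows exactly order $m$. We then flatten the tangency, as in \cite{WY13}, and cancel the expansion in the middle of a tall tower, as in \cite{Bo02}.

\subsection*{Organization of the paper}
Section~\ref{sec:green} sets up the Green's functions. Sections~\ref{sec:descent} and~\ref{sec:stab} prove part~(1) of Theorem~\ref{thm:main}, and Sections~\ref{sec:crit}--\ref{sec:flat} prove part~(2). Section~\ref{sec:schr} treats Schr\"odinger cocycles.

\section{Complexification and Green's functions}\label{sec:green}

\subsection{Conventions}
From now on, $\alpha$ and $A$ are as in Theorem~\ref{thm:main}. Conjugating by $\diag(1,-1)$, we may assume $d\ge0$. If $\omega=0$, then $A$ is uniformly hyperbolic and $L$ is Lipschitz near $A$ in $C^0$, so we assume $\omega\ge1$. By \cite[Theorems~5 and~6]{Av15}, for all small $y\ne0$ the cocycle $A(\cdot+iy)$ is uniformly hyperbolic and
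\begin{equation}\label{eq:affine}
L(A,y)=L(A)+2\pi\omega|y|.
\end{equation}
We use two further standard facts. An $\SL(2,\C)$ cocycle over an irrational rotation is uniformly hyperbolic if no nonzero vector has a bounded two-sided orbit \cite{SS74}. If an analytic cocycle $B$ is uniformly hyperbolic at height $y$, and $\lambda$ is its multiplier on a continuous nonvanishing unstable section, then \cite{Av15}
\begin{equation}\label{eq:wind}
L(B,y)=\int_\T\log|\lambda|\,dx,\qquad \omega(B,y)=-\wind\lambda .
\end{equation}

A \emph{denominator} means the denominator of a convergent of $\alpha$. For every $\eps>0$, continued fractions give the following.
\begin{enumerate}
\item[(R1)] If $M$ is a denominator, the points $j\alpha$, $0\le j<M$, are $1/(2M)$-separated in $\T$.
\item[(R2)] For large $X$, the interval $[X,X^{1+\eps}]$ contains two consecutive denominators.
\item[(R3)] For small $\rho$, any $\rho^{-1-\eps}$ consecutive points of an orbit meet every interval of length $\rho/4$.
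\end{enumerate}

All cocycles below are real on $\T$. Unless otherwise indicated, they are bounded on their domains, together with their first derivatives, by a constant $\Lambda\ge2$ depending only on $A$. The letter $C$ denotes constants that may depend on $\alpha$, $A$, and fixed parameters, but not on scales.

Boundary conditions are written in Cayley coordinates, obtained by conjugating with the unitary matrix $2^{-1/2}\left(\begin{smallmatrix}1&-i\\1&i\end{smallmatrix}\right)$. There, real matrices belong to $\SU(1,1)$ and preserve $Q(\xi)=\xi^*\Sigma\xi$, where $\Sigma=\diag(1,-1)$. The real direction of angle $\vartheta$ is spanned by $(1,e^{2i\vartheta})^T$. The upper-left entry of a loop of degree $d$ has winding number $-d$.

\subsection{The whole line}
For a cocycle $B$ and a sequence $\xi:\Z\to\C^2$, set
\[
(\DD_z\xi)_j=\xi_j-B(z+(j-1)\alpha)\xi_{j-1}.
\]
A \emph{solution} is a sequence with $\DD_z\xi=0$. Put $B_{-n}(z)=B_n(z-n\alpha)^{-1}$. If $B$ is uniformly hyperbolic at height $\Im z$, with unstable projection $P$, the inverse of $\DD_z$ on bounded sequences has kernel
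\[
G_z(j,k)=B_{j-k}(z+k\alpha)\bigl(\mathbf 1_{j\ge k}I-P(z+k\alpha)\bigr).
\]

\begin{definition}
Let $0<c\le1$ and $K\ge2/c$. The cocycle is \emph{$(K,c)$-hyperbolic at height $t$} if it is uniformly hyperbolic there and $\|G_z(j,k)\|\le Ke^{-c|j-k|}$ whenever $\Im z=t$. A point $z$ is \emph{$(K,c,n)$-regular} if
\[
|\xi_0|\le K\sum_k e^{-c|k|}|(\DD_z\xi)_k|\qquad\text{for all $\xi$ supported in $[-n,n]$}.
\]
A point $x\in\T$ is \emph{$n$-expansive} if $2|\xi_0|\le\max_{|k|\le n}|\xi_k|$ whenever $\DD_x\xi=0$.
\end{definition}

By real symmetry, $(K,c)$-hyperbolicity at heights $t$ and $-t$ are equivalent. At a regular point, truncating an arbitrary sequence to $[-l,l]$, where $l\le n$, gives
\begin{equation}\label{eq:trunc}
|\xi_0|\le K\sum_{-l<k\le l}e^{-c|k|}|(\DD_z\xi)_k|+CKe^{-cl}\max\{|\xi_{-l}|,|\xi_l|\}.
\end{equation}

\begin{lemma}\label{lem:basic}
The following hold for a sufficiently large constant $C$.
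\begin{enumerate}
\item If every point of height $t$ is $(K,c,n)$-regular and $Ke^{-cn/2}\le1/C$, then $B$ is $(2K,c/2)$-hyperbolic at height $t$.
\item Let $B^s$, $0\le s\le1$, be a smooth path of analytic cocycles with $\|\partial_sB^s\|\le\delta$ at height $t$. If $B^0$ is $(K,c)$-hyperbolic there and $\delta K\le c/C$, then $B^1$ is $(2K,c/2)$-hyperbolic there, $\omega(B^1,t)=\omega(B^0,t)$, and $|L(B^1,t)-L(B^0,t)|\le CK\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), inequality \eqref{eq:trunc} excludes nonzero bounded solutions, which gives uniform hyperbolicity. For $\xi=G_z(\cdot,k)\phi$ with $|\phi|=1$, it yields
$|\xi_j|\le Ke^{-c|j-k|}+\frac12e^{-cn/2}\max|\xi_{j\pm n}|$.
Iteration proves the claim.

In (2), the Neumann series for the inverse of $\DD_z$ converges with the weight $e^{c|j-k|/2}$, because $\sum_ke^{c|j-k|/2}\|G_z(j,k)\|\le CK/c$. Hence the whole path is $(2K,c/2)$-hyperbolic. By \eqref{eq:wind}, the acceleration is constant along it, and $\partial_sL=\Re\int\tr(PB^{-1}\partial_sB)\,dx$.
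\end{proof}

\subsection{Finite intervals}
A column $v=(1,p)^T$ and a row $w=(1,p')$ form an \emph{admissible pair} if $|p|,|p'|\le1/2$. Set $f_M(z)=wB_M(z)v$. The boundary value problem
\begin{equation}\label{eq:bvp}
(\DD_z\xi)_j=\phi_j\quad(1\le j\le M),\qquad \xi_0\in\C v,\qquad w\xi_M=0
\end{equation}
is uniquely solvable exactly when $f_M(z)\ne0$. Its kernel is
\begin{equation}\label{eq:GM}
G^M_z(j,k)=\mathbf 1_{j\ge k}B_{j-k}(z+k\alpha)-\frac{B_j(z)\,v\,w\,B_{M-k}(z+k\alpha)}{f_M(z)} .
\end{equation}
For real $z$, we have $Q(B_Mv)=Q(v)\ge3/4$, so $|f_M|\ge1/4$. Deforming $p,p'$ to zero shows that $\wind f_M=-M\deg B$ on $\T$. Moreover, a solution of \eqref{eq:bvp} satisfies $Q(\xi_{j-1})=Q(\xi_j-\phi_j)$ and $Q(\xi_M)\le0\le Q(\xi_0)$. Summing over $j$ gives
\begin{equation}\label{eq:accretive}
\Re\sum_j\phi_j^*\Sigma\Bigl(\tfrac12\phi_j-(G^M_z\phi)_j\Bigr)\ge0\qquad(z\in\R).
\end{equation}

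\begin{lemma}\label{lem:finite}
Let $B$ be analytic and $(K,c)$-hyperbolic at height $h$, and let $M\ge Cc^{-1}\log K$. Every admissible pair satisfies
$\int_\T\log|f_M(x\pm ih)|\,dx\le ML(B,h)+C\log K$.
There is an admissible pair, independent of $M$, for which $f_M$ has no zeros on the lines $\Im z=\pm h$ and
\begin{enumerate}
\item $\int_\T\log|f_M(x\pm ih)|\,dx\ge ML(B,h)-C\log K$;
\item $\wind f_{M+1}(\cdot\pm ih)-\wind f_M(\cdot\pm ih)=\mp\omega(B,h)$;
\item $\|G^M_z(j,k)-G_z(j,k)\|\le K^Ce^{-c\min\{j,M-j\}}$ on these lines.
\end{enumerate}
\end{lemma}
\begin{proof}
On the two lines, choose continuous unstable and stable unit vectors $u,s$, and write $B_Mu=\lambda_Mu(\cdot+M\alpha)$. Then $|\lambda_M|\ge K^{-1}e^{cM}$, $K^{-1}\le|\det(u,s)|\le1$, and
\begin{equation}\label{eq:fM}
f_M(z)=\lambda_M(z)\,\bigl(wu(z+M\alpha)\bigr)\frac{\det(v,s(z))}{\det(u(z),s(z))}+O(Ke^{-cM}).
\end{equation}
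With \eqref{eq:wind}, this proves the upper bound.

Differentiating $\DD_z^{-1}$ gives $\|P'\|\le CK^2/c$. Since $\|P\|\ge1$, the range and kernel of $P$ trace curves of length at most $CK^3$ in $\C\mathbb P^1$. Their $\beta$-neighborhoods have area at most $CK^3\beta$. For $\beta=K^{-C}$, we can therefore choose $v,w$ with $|\det(v,s)|\ge\beta$ and $|wu|\ge\beta$ on both lines. The first term in \eqref{eq:fM} then dominates, and (1) and (2) follow from \eqref{eq:wind}.

For $|\phi|=1$, the difference $\eta=(G^M_z-G_z)(\cdot,k)\phi$ is a solution on $[0,M]$. Its stable and unstable components satisfy $|\eta^s_j|\le Ke^{-cj}|\eta^s_0|$ and $|\eta^u_j|\le Ke^{-c(M-j)}|\eta^u_M|$. The boundary conditions give
\[
\beta|\eta^s_0|\le CK(1+e^{-cM}|\eta^u_M|),\qquad
\beta|\eta^u_M|\le CK(1+e^{-cM}|\eta^s_0|).
\]
Thus $|\eta_0^s|,|\eta_M^u|\le CK/\beta$, which proves (3).
\end{proof}

\section{A resolvent estimate between two heights}\label{sec:descent}

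The next proposition carries a bound on the Green's function from one height to a lower one. The number $m$ enters here.

\begin{proposition}\label{prop:descent}
There is a constant $C_0$, depending only on $\omega$, such that for every $\theta\in(0,1/10)$ the following holds with some $C_\theta$. Let $B$ be a cocycle of degree $d$, analytic on $|\Im z|\le H\le1$, with $\omega(B,H)\le\omega$. Suppose that $B$ is $(K,c)$-hyperbolic at heights $H$ and $h\in(0,H/2]$. Let $M$ be a denominator with $M\min\{c,H\}\ge C_\theta\log K$, and set $c'=\theta^2c/2$ and $n=\lfloor\theta M\rfloor-1$.
\begin{enumerate}
\item For $0<y\le h/4$, there is $t\in[y,2y]$ such that every point of height $t$ is $(K',c',n)$-regular, where
\[
K'=C_0K(h/y)^{m+C_0\theta}e^{C_0Mh}.
\]
\item For $0<\rho<\min\{h,1/(2M)\}$, there is $X\subset\T$ with $\#X\le C_0$ such that every $x\in\T$ at distance at least $\rho$ from $\bigcup_{|j|\le M}(X+j\alpha)$ is $(K'',c',n)$-regular, where $K''=C_0K(h/\rho)^{C_0}e^{C_0Mh}$.
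\end{enumerate}
\end{proposition}
\begin{proof}
Use the admissible pair given by Lemma~\ref{lem:finite} at height $h$. Let $Z$ be the set of zeros of $f_M$ in $|\Im z|<h$, taken modulo $1$ and with multiplicity. Let $Z^+$ consist of those with positive imaginary part.

\medskip
\noindent{\it Step 1. Count the zeros.}
The function $y\mapsto\int_\T\log|f_M(x+iy)|\,dx$ is convex, with derivative $-2\pi\wind f_M(\cdot+iy)$. At $y=0$ this derivative is $2\pi dM$. By Lemma~\ref{lem:finite}, its difference quotients on $[h,H]$ and $[-H,-h]$ are respectively at most $b$ and at least $-b$, where $b=2\pi\omega M+CH^{-1}\log K$. Hence
\begin{equation}\label{eq:zeros}
\#Z\le(2\omega+\theta)M,\qquad \#Z^+\le(\omega-d+\theta)M .
\end{equation}

\medskip
\noindent{\it Step 2. Remove all poles.}
The Blaschke factors of the strip $|\Im z|<h$ are
\[
b_\zeta(z)=\frac{\sinh\frac{\pi}{4h}(z-\zeta)}{\cosh\frac{\pi}{4h}(z-\bar\zeta)} .
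\]
They have modulus one on the boundary. Writing $\frac\pi{2h}(z-\zeta)=a_1+ia_2$, we have $|b_\zeta|^{-2}\le1+2/(\cosh a_1-\cos a_2)$. With an absolute constant $C$, it follows that
\begin{equation}\label{eq:strip}
0\le-\log|b_\zeta(z)|\le\log^+\frac h{|z-\zeta|}+Ce^{-|\Re(z-\zeta)|/h}.
\end{equation}
Set $\mathfrak g_\zeta=-\sum_{l\in\Z}\log|b_{\zeta+l}|$ and
\[
U(z)=\sum_{\zeta\in Z}\mathfrak g_\zeta(z),\qquad
U^+(z)=\sum_{\zeta\in Z^+}\bigl(\mathfrak g_\zeta(z)+\mathfrak g_{\bar\zeta}(z)\bigr).
\]
Let $j,k\in[\theta M,(1-\theta)M]$. Lemma~\ref{lem:finite}(3) bounds $\|G^M_z(j,k)\|$ by $2Ke^{-\theta c|j-k|/2}$ on the boundary. By \eqref{eq:GM}, $\log\|G^M_z(j,k)\|-U(z)$ is subharmonic. Therefore
\begin{equation}\label{eq:crude}
\|G^M_z(j,k)\|\le2Ke^{U(z)}e^{-\theta c|j-k|/2}\qquad(|\Im z|\le h).
\end{equation}

\medskip
\noindent{\it Step 3. Remove only the upper poles.}
The product $\Pi=\prod_{\zeta\in Z^+}\prod_{l\in\Z}b_{\zeta+l}b_{\bar\zeta+l}$ converges and is 1-periodic. It is nonnegative on $\R$, and $|\Pi|=e^{-U^+}$. Let $\phi$ be a unit vector supported on $\{j,k\}$, and let $\Phi(z)$ be $\Pi(z)$ times the sum in \eqref{eq:accretive}. Then $\Phi$ is holomorphic on $0\le\Im z\le h$. It satisfies $\Re\Phi\ge0$ on the lower boundary and $|\Phi|\le K_1:=5K$ on the upper one.

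Consequently, $\Psi=\Phi+2K_1$ has real part at least $K_1$ throughout. The harmonic function $\Re(1/\Psi)$ is positive, and is at least $1/(9K_1)$ on the upper boundary. As in the boundary estimate of \cite{XX26}, the minimum principle gives $\Re(1/\Psi)\ge t/(9K_1h)$ at height $t$. Thus $|\Phi|\le11K_1h/t$ there. By polarization, $\|G^M_z(j,k)\|\le CK(h/t)e^{U^+(z)}$, with an absolute constant. Taking a geometric mean with \eqref{eq:crude}, we obtain
\begin{equation}\label{eq:signed}
\|G^M_z(j,k)\|\le CK\frac ht\,e^{U^+(z)+\theta U(z)}e^{-c'|j-k|}\qquad(\Im z=t>0).
\end{equation}

\medskip
\noindent{\it Step 4. Average over translates.}
Let $\mathcal J=\Z\cap[2\theta M,(1-2\theta)M]$, so that $\#\mathcal J\ge(1-5\theta)M$. If $j\in\mathcal J$ and $\xi$ is supported in $[-n,n]$, the shift of $\xi$ by $j$ satisfies the boundary conditions in \eqref{eq:bvp}. Hence
\[
\xi_0=\sum_{k=-n}^{n+1}G^M_{z-j\alpha}(j,j+k)(\DD_z\xi)_k .
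\]
To prove that $z$ is regular, we may thus apply \eqref{eq:crude} or \eqref{eq:signed} at $z-j\alpha$ for any one $j\in\mathcal J$. By (R1) and \eqref{eq:strip}, for $\mathcal J'\subset\mathcal J$,
\begin{equation}\label{eq:orbitsum}
\sum_{j\in\mathcal J'}\mathfrak g_\zeta(z-j\alpha)\le\log^+\frac h{\delta}+C(1+Mh),
\end{equation}
where $C$ is absolute and $\delta$ is the distance modulo $1$ from $\zeta$ to $\{z-j\alpha:j\in\mathcal J'\}$.

For (1), use $\delta\ge|t-\Im\zeta|$. The mean of $\log^+(h/|t-\Im\zeta|)$ over $t\in[y,2y]$ is at most $\log(h/y)+C$. Let $U^*$ be a positive combination of functions $\mathfrak g_\zeta$ with total weight $\mu M$. We can then choose $t\in[y,2y]$ so that every $z$ of height $t$ satisfies
\[
\min_{j\in\mathcal J}U^*(z-j\alpha)\le\frac{\mu}{1-5\theta}\Bigl(\log\frac hy+C(1+Mh)\Bigr).
\]
If $d=0$, take $U^*=U$ and use \eqref{eq:crude}. If $d>0$, take $U^*=U^++\theta U$ and use \eqref{eq:signed}. In both cases, \eqref{eq:zeros} gives (1).

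For (2), attach to $x\in\T$ all zeros $\zeta\in Z$ such that $\|x-j\alpha-\Re\zeta\|_\T<\rho/2$ for some $j\in\mathcal J$. Call $x$ exceptional if at least half of the indices $j\in\mathcal J$ occur in this way. By (R1), an exceptional point has at least $M/4$ zeros attached to it. Let $X$ be a maximal family of exceptional points with disjoint sets of attached zeros. Then $\#X\le4(2\omega+1)$, and every exceptional point is at distance less than $\rho$ from $\bigcup_{|j|\le M}(X+j\alpha)$. For any other $x$, apply \eqref{eq:orbitsum} to the indices that do not occur. One of them satisfies $U(x-j\alpha)\le C(2\omega+1)(\log(h/\rho)+1+Mh)$, and \eqref{eq:crude} completes the proof.
\end{proof}

\section{Stability above the critical regularity}\label{sec:stab}

We start by applying Proposition~\ref{prop:descent} to $A$ on a fixed strip.

\begin{lemma}\label{lem:initial}
For every $\eps\in(0,1)$, there are $c,\eta\in(0,1)$ such that the following hold for every large denominator $M$.
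\begin{enumerate}
\item If $e^{-2\eta M}\le y\le e^{-\eta M}$, then $A$ is $(y^{-m-\eps},c)$-hyperbolic at some height in $[y,2y]$.
\item There is $X\subset\T$ with $\#X\le C_0$ such that every point at distance at least $e^{-\eta M}$ from $\bigcup_{|j|\le M}(X+j\alpha)$ is $M$-expansive for $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\theta$ with $C_0\theta<\eps/3$, and put $c_*=\min\{1,L(A)/2\}$. Choose $\eta$ small compared with $\theta^3c_*/(C_0+m)$, and then a small $h$ with $C_0h<\eps\eta/3$. By \eqref{eq:affine}, \eqref{eq:wind}, and unique ergodicity, $A$ is $(K,c_*)$-hyperbolic at heights $h$ and $H=2h$ for some $K$.

Apply Proposition~\ref{prop:descent}, with $\rho=e^{-\eta M}$ in its second part. For large $M$, we have $K'\le y^{-m-\eps}/2$, and both $K'e^{-c'n/2}$ and $K''e^{-c'n/2}$ tend to zero. Now (1) follows from Lemma~\ref{lem:basic}(1), and (2) from \eqref{eq:trunc}.
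\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Choose $\eps\in(0,1)$ with $(m+2\eps)(1+\eps)^2<r$, and $\theta$ with $C_0\theta<\eps/2$. Apply Lemma~\ref{lem:initial} with $\eps/2$, and fix a sufficiently small $y_0$ of the form $e^{-\eta M}$. Set
\[
y_{k+1}=y_k^{1+\eps},\qquad K_k=y_k^{-m-\eps},\qquad c_k=\frac c2\Bigl(\frac{\theta^2}{8}\Bigr)^k .
\]
Although $c_k$ tends to zero, it satisfies $1/c_k\le(\log(1/y_k))^C$ with $C$ independent of $y_0$.

Write $\widetilde A=Ae^W$ with $W\in C^r(\T,\mathfrak{sl}(2,\R))$. Suppose that $\delta=\|W\|_{C^r}$ is small in terms of $y_0$. Let $W^k$ be the de la Vall\'ee Poussin mean of $W$ of order $\lfloor1/y_k\rfloor$, so that $\|W-W^k\|_{C^0}\le C\delta y_k^r$ and $\|W^k\|_{C^1}\le C\delta$. A trigonometric polynomial of degree $O(1/y)$ grows by at most a constant factor on $|\Im z|\le2y$. Thus $B^k=Ae^{W^k}$ and its derivative are bounded by $\Lambda$ on $|\Im z|\le2y_k$, and
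\begin{equation}\label{eq:approx}
\|W^{k+1}(z)-W^k(z)\|\le C\delta y_k^r\qquad(|\Im z|\le2y_{k+1}).
\end{equation}

We construct heights $t_k\in[y_k,2y_k]$ such that
\begin{equation}\label{eq:ind}
B^k\text{ is $(K_{k+1},c_k)$-hyperbolic at heights $t_k$ and $t_{k+1}$},\qquad \omega(B^k,t_k)\le\omega .
\end{equation}
For $k=0$, this follows from Lemmas~\ref{lem:initial}(1) and~\ref{lem:basic}(2). Assume \eqref{eq:ind}, and choose a denominator $M\in[y_k^{-1-\eps/2},y_k^{-1-\eps}]$ by (R2). With $H=t_k$ and $h=t_{k+1}$, we have
\[
Mh\le2,\qquad M\min\{c_k,H\}\ge y_k^{-\eps/2}\ge C_\theta\log K_{k+1}.
\]
Proposition~\ref{prop:descent}(1), with $y=y_{k+2}$, gives a height $t_{k+2}$ and a constant
\[
K'\le CK_{k+1}(y_{k+1}/y_{k+2})^{m+\eps/2}\le K_{k+2}/4 .
\]
By Lemma~\ref{lem:basic}(1), $B^k$ is $(K_{k+2}/2,2c_{k+1})$-hyperbolic at height $t_{k+2}$. The same is true at height $t_{k+1}$. Since $y_k^rK_{k+2}\le y_k^\eps$, estimate \eqref{eq:approx} allows us to apply Lemma~\ref{lem:basic}(2) at both heights. Convexity gives $\omega(B^k,t_{k+1})\le\omega$, so \eqref{eq:ind} holds for $k+1$.

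Put $\ell_k=L(B^k,t_k)-2\pi\omega t_k$. The function $L(B^k,t)-2\pi\omega t$ is nonincreasing on $[0,t_k]$. Together with Lemma~\ref{lem:basic}(2) and \eqref{eq:affine}, this yields
\[
L(B^k)\ge\ell_k,\qquad \ell_{k+1}\ge\ell_k-C\delta y_k^\eps,\qquad \ell_0\ge L(A)-C\delta .
\]
Hence $L(B^k)\ge L(A)-C\delta$ for all $k$. Since $B^k\to\widetilde A$ uniformly on $\T$, upper semicontinuity gives $L(\widetilde A)\ge L(A)-C\delta$.
\end{proof}

The same induction gives a large deviation estimate for smooth perturbations, which is needed in Section~\ref{sec:flat}.

\begin{proposition}\label{prop:ldt}
There are an integer $r_0>m$, constants $\gamma\in(0,1)$ and $n_0$, and a bounded $C^{r_0}$-neighborhood $\mathcal U$ of $A$ with the following property. For $\widetilde A\in\mathcal U$ and $n\ge n_0$, the set of points that are not $n$-expansive for $\widetilde A$ has measure at most $\exp(-n^\gamma)$.
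\end{proposition}
\begin{proof}
Run the preceding induction with $\eps=1/2$ and a large $r=r_0$. At step $k$, also apply Proposition~\ref{prop:descent}(2) with $\rho=y_k^3$. Outside a set of measure $CM\rho\le y_k$, every point is $(y_k^{-C_1},c_{k+1},\lfloor\theta M\rfloor-1)$-regular for $B^k$, where $C_1$ depends only on $\omega$. Take $r_0\ge C_1+1$. At such a point, \eqref{eq:trunc} shows that every solution for $\widetilde A$ satisfies
\[
|\xi_0|\le Cy_k^{-C_1}\bigl(y_k^{r_0}/c_{k+1}+e^{-c_{k+1}l}\bigr)\max_{|j|\le l}|\xi_j| .
\]
The factor is at most $1/2$ for $l=\lceil(\log(1/y_k))^{C}\rceil$. Expansivity persists when $l$ is increased, and $\log y_{k+1}=\frac32\log y_k$. The assertion follows for all large $n$.
\end{proof}

\section{Counting tangencies}\label{sec:crit}

\subsection{Hyperbolic segments}
For $Y\in\SL(2,\R)$ with $\|Y\|>1$, let $s(Y),u(Y)\in\R/\pi\Z$ be the directions most contracted by $Y$ and $Y^{-1}$, respectively. For an admissible pair, define $\nu^\pm$ by requiring that $Yv$ be proportional to $(1,\nu^-)^T$ and $wY$ to $(1,\nu^+)$. For the standard pair $p=p'=0$, the singular value decomposition gives
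\begin{equation}\label{eq:svd}
\nu^-=\sqrt{1-|f|^{-2}}\,e^{2iu(Y)},\quad
\nu^+=-\sqrt{1-|f|^{-2}}\,e^{-2is(Y)},\quad
\|Y\|=|f|+\sqrt{|f|^2-1},
\end{equation}
where $f=wYv$. The orbit segment $x_0,\dots,x_0+N\alpha$ is \emph{$n$-hyperbolic} if $x_0+j\alpha$ is $n$-expansive for $n\le j\le N-n$. Subsegments inherit this property.

\begin{lemma}\label{lem:segment}
Let $n$ be large and $B\in\mathcal U$. Suppose that the segment of length $N$ starting at $x_0$ is $n$-hyperbolic. Let $|x-x_0|\le e^{-n^3}$, where $x$ may be complex if $B=A$, and put $Y=B_N(x)$. For every admissible pair, the following hold.
\begin{enumerate}
\item We have $f_N(x)\ne0$, and $\|G^N_x(j,k)\|$ and $|\nu^\pm|$ are at most $e^{n^3}$. If $N\ge n^7$, then $|f_N(x)|\ge e^{\sqrt N}$ and $\|Y\|\ge e^{\sqrt N}$.
\item If $n^7\le N'\le N$, passing to the final subsegment of length $N'$ and to another admissible pair changes $\nu^-$ by at most $e^{-\sqrt{N'}}$. The same holds for $\nu^+$ and the initial subsegment. For real $x$, the same bounds hold for $u(Y)$ and $s(Y)$, respectively.
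\item If $x$ is real and $N\ge n^7$, the derivatives of orders $1,\dots,r_0$ of $u(Y)$, $s(Y)$, and $N^{-1}\log\|Y\|$ are at most $e^{n^3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
First take $x=x_0$, and let $\xi$ be a solution. Given $0\le a\le j\le b\le N$, apply expansivity repeatedly, starting at $j$, until reaching an index within $n$ of $a$ or $b$. This gives
\begin{equation}\label{eq:mane}
|\xi_j|\le2\Lambda^n\max\{2^{-(j-a)/n}|\xi_a|,\ 2^{-(b-j)/n}|\xi_b|\}.
\end{equation}
Choose $l\le Cn^2$ with $\Lambda^{2n}2^{-l/n}\le1/16$, and suppose $N\ge4l$. By \eqref{eq:mane},
\begin{equation}\label{eq:double}
2|\xi_j|\le\max\{|\xi_i|:|i-j|\le2l,\ 0\le i\le N\}
\end{equation}
for $l\le j\le N-l$. This also holds for $j<l$ if $\xi_0\in\C v$. Indeed, conservation of $Q$ then gives $|\xi_0|\le2|\xi_l|$. Applying \eqref{eq:mane} on $[0,j+2l]$ at the index $l$ yields $|\xi_0|\le\frac14\Lambda^{-n}|\xi_{j+2l}|$, and applying it at $j$ yields \eqref{eq:double}. Symmetrically, \eqref{eq:double} holds for $j>N-l$ if $w\xi_N=0$.

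On the index range in \eqref{eq:double}, the sequence $G^N(\cdot,k)\phi$ differs from such a solution by at most $\Lambda^{4l}|\phi|$. It equals one if $|j-k|>2l$. Iterating \eqref{eq:double}, we obtain
\begin{equation}\label{eq:segG}
\|G^N_x(j,k)\|\le\exp\Bigl(Cn^2-\frac{|j-k|}{Cn^2}\Bigr).
\end{equation}
For $N<4l$, this follows directly from \eqref{eq:GM} and $|f_N|\ge1/4$. A Neumann series extends solvability and \eqref{eq:segG} to $|x-x_0|\le e^{-n^3}$. The identity
\[
\partial_xG^N(j,k)=\sum_iG^N(j,i)B'(x+(i-1)\alpha)G^N(i-1,k)
\]
extends the bound to derivatives of order at most $r_0$.

By \eqref{eq:GM},
\[
G^N(0,N)=-\frac{vw}{f_N},\qquad \frac{f_N'}{f_N}=-\sum_j\tr\bigl(G^N(j-1,j)B'(x+(j-1)\alpha)\bigr).
\]
If $w=(1,0)$, the solution ending at $\xi_N=(1,\nu^-)^T$ equals $-G^N(j,N)(1,0)^T$ for $j<N$. Thus $\nu^-$ and its derivatives are at most $e^{Cn^2}$. The difference of the two values of $\nu^-$ in (2) is the determinant of two such solutions. This determinant is independent of the index, and at $N-N'$ it is at most $\exp(Cn^2-N'/(Cn^2))$. The argument for $\nu^+$ is the same with rows. All assertions now follow from \eqref{eq:svd} and \eqref{eq:segG} for large $n$.
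\end{proof}

\subsection{Critical intervals}

\begin{lemma}\label{lem:intervals}
For arbitrarily large $n$, there are $\rho\ge e^{-n}$ and at most $C_0$ closed intervals of length $8\rho$ with the following properties. Let $\II$ be their union, let $\II^0$ be the union of the concentric open intervals of length $2\rho$, and put $T=n^{100}$.
\begin{enumerate}
\item The translates of these intervals by $j\alpha$, $0\le j\le T$, are pairwise disjoint.
\item Every point that is not $n$-expansive for $A$ lies in $\II^0+j\alpha$ for some $|j|<n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the centers $X$ from Lemma~\ref{lem:initial}(2), with $n=M+1$ and $\rho=e^{-\eta M}$. Then (2) holds. If (1) fails, there is a nontrivial relation $\|x-x'-j\alpha\|_\T\le8\rho$ with $x,x'\in X$ and $|j|\le n^{100}$. Since $n$ is polynomial and $\rho$ exponentially small in $M$, the Roth condition forces $x\ne x'$. Delete $x'$ and replace $(n,\rho)$ by $(2n^{100},9\rho)$. This preserves (2), and the process stops after at most $C_0$ steps.
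\end{proof}

Fix such an $n$. A segment with no interior point in $\II^0$ is $n$-hyperbolic for $A$. We can therefore define the \emph{angle function}
\[
g(x)=u\bigl(A_T(x-T\alpha)\bigr)-s\bigl(A_T(x)\bigr),\qquad x\in\II,
\]
choosing a continuous real lift on each interval. The zeros of $\sin g$ are the tangencies at this scale. They are the only obstruction to expansivity, even after the cocycle is rotated on $\II$.

\begin{lemma}\label{lem:glue}
Let $\varphi:\T\to\R$ be any function vanishing outside $\II$, and put $B=Ae^{\varphi J}$. A point is $n^{14}$-expansive for $B$ unless it lies within $n$ iterates of some $x\in\II$ with $|\sin(g+\varphi)(x)|<e^{-n^6}$.
\end{lemma}
\begin{proof}
If there is no visit to $\II$ within $n$ iterates, use Lemma~\ref{lem:intervals}(2). Otherwise, let $x$ be the visit and put $l=n^{13}$. Then $Y=B_l(x-l\alpha)=A_l(x-l\alpha)$ and $X=B_l(x)=A_l(x)e^{\varphi(x)J}$. By Lemma~\ref{lem:segment}, both norms are at least $e^{\sqrt l}$. Unit vectors $u,s$ along $u(Y),s(X)$ satisfy $|\det(u,s)|\ge e^{-n^6}/2$. Hence every $\xi\in\C^2$ satisfies
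\[
|Y^{-1}\xi|+|X\xi|\ge e^{\sqrt l}\bigl(|\det(\xi,u)|+|\det(\xi,s)|\bigr)
\ge e^{\sqrt l}|\det(u,s)||\xi|\ge4\Lambda^n|\xi| .
\]
This implies expansivity at all points within $n$ iterates of $x$.
\end{proof}

By Lemma~\ref{lem:initial}(1) and (R2), we may fix $y$ with
\[
n^4\le\log(1/y)\le n^5
\]
such that $A$ is $(y^{-m-1},c)$-hyperbolic at height $y$, with $c$ independent of $n$.

\begin{proposition}\label{prop:count}
The function $\sin g$ extends holomorphically to $\II+i[-y,y]$ and has exactly $2\omega$ zeros $z_1,\dots,z_{2\omega}$ there, counted with multiplicity. Their real parts lie in $\II^0$, and $|\sin g|\ge e^{-Cn^3}$ on $\II\setminus\II^0$. On each component $I$ of $\II$,
\begin{equation}\label{eq:factor}
\sin g(x)=E(x)\prod_{\Re z_k\in I}(x-z_k),\qquad |E|\ge y^C,\qquad\|E\|_{C^{r_0}}\le e^{Cn^3},
\end{equation}
with $E$ real.
\end{proposition}
\begin{proof}
Use the admissible pair of Lemma~\ref{lem:finite} at height $y$. Let $z$ lie in the complex $e^{-n^3}$-neighborhood $\Omega$ of a component $I$, and let $1\le j,j'\le T$. Define
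\[
F_{j,j'}(z)=1+\nu^-\bigl(A_j(z-j\alpha)\bigr)\,\nu^+\bigl(A_{j'}(z)\bigr).
\]
With $e_1=(1,0)^T$, we have
\begin{equation}\label{eq:split}
f_{j+j'}(z-j\alpha)=\bigl(e_1^TA_j(z-j\alpha)v\bigr)\bigl(wA_{j'}(z)e_1\bigr)F_{j,j'}(z).
\end{equation}
Lemma~\ref{lem:segment} applies to both halves of the segment, so the first two factors have no zeros in $\Omega$.

Put $l=n^{12}$. Changing one index of $F_{j,j'}$ within $[l,T]$ changes this function by at most $e^{n^3-n^6}$. Replacing $|f|^2$ by $f(z)\overline{f(\bar z)}$ in \eqref{eq:svd} extends $e^{2ig}$ holomorphically to $\Omega$. By reflection, $e^{-2ig}$ extends as well, and both functions are bounded by $e^{Cn^3}$. Thus $g$ extends, and
\begin{equation}\label{eq:Fg}
|F_{j,j'}-(1-e^{2ig})|\le e^{Cn^3-n^6}\qquad(j,j'\ge l).
\end{equation}

By \eqref{eq:GM}, the upper-left entry of $G^{j+j'}_{z-j\alpha}(j,j)$ is $1-1/F_{j,j'}(z)$. Consider the rectangle $\mathcal R=I+i[-y,y]$, and let $j+j'\ge l$. On its horizontal sides, Lemma~\ref{lem:finite}(3) gives $|F_{j,j'}|\ge y^C$. If $z\in\mathcal R$ and $\Re z\notin\II^0$, the whole segment through $\Re z$ is $n$-hyperbolic, so $|F_{j,j'}(z)|\ge e^{-2n^3}$. Let $\mu_I(j,j')$ be the number of zeros of $F_{j,j'}$ in $\mathcal R$. By Rouch\'e's theorem, this number is unchanged when one index varies within $[l,T]$. For $j,j'\ge l$, it equals the number $\mu_I$ of zeros of $\sin g$ in $\mathcal R$.

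Let $M\in\{2l,2l+1\}$. If $|\Im z|\le y$ and the segment of length $M$ starting at $\Re z$ has no interior point in $\II$, then $f_M(z)\ne0$ by Lemma~\ref{lem:segment}. The rectangles $\mathcal R-j\alpha$ are disjoint. By \eqref{eq:split}, the number of zeros of $f_M$ in $|\Im z|<y$ is therefore
\[
\sum_I\sum_{j=1}^{M-1}\mu_I(j,M-j).
\]
When $M$ passes from $2l$ to $2l+1$, match each term with the term obtained by increasing its larger index, taking the second in case of equality. Only $\sum_I\mu_I(l+1,l)=\sum_I\mu_I$ remains unmatched. By Lemma~\ref{lem:finite}(2) and the argument principle, the number of zeros increases by $2\omega$. Hence $\sum_I\mu_I=2\omega$.

The lower bounds for $F_{l,l}$ pass to $\sin g$ by \eqref{eq:Fg}. The quotient $E$ in \eqref{eq:factor} is real by symmetry and has no zeros in $\mathcal R$. It is at least $y^C$ in modulus on $\partial\mathcal R$, and hence throughout $\mathcal R$. It is at most $e^{Cn^3}$ on $\partial\Omega$, and Cauchy's estimates bound its derivatives.
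\end{proof}

\subsection{Unfolding and signs}

\begin{proposition}\label{prop:unfold}
There are disjoint intervals $J_1,\dots,J_{2\omega}\subset\II$ of length $y$ and signs $\sigma_k=\pm1$ with
\[
\sigma_1+\dots+\sigma_{2\omega}=2d
\]
such that the following holds. For any points $x_k\in J_k$, there is a smooth function $\varphi$, supported in $\II$, with $\|\varphi\|_{C^{r_0}}\le y^{1/2}$ and
\begin{equation}\label{eq:unfold}
\begin{gathered}
(g+\varphi)(x_k)\in\pi\Z,\qquad \sigma_k(g+\varphi)'(x_k)\ge y^C,\\
|\sin(g+\varphi)(x)|\ge y^C\prod_k\|x-x_k\|_\T\qquad(x\in\II).
\end{gathered}
\end{equation}
\end{proposition}
\begin{proof}
Choose $J_k$ within $Cy$ of $\Re z_k$, at mutual distances at least $y$. On a component $I$, let $\chi$ be a standard cutoff, supported in the interior and equal to one on the middle half. With products as in \eqref{eq:factor}, set
\[
\Delta=E\cdot\Bigl(\prod(x-x_k)-\prod(x-z_k)\Bigr),\qquad \varphi=\arg(1+i\chi\Delta e^{-ig}).
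\]
Then $\|\varphi\|_{C^{r_0}}\le ye^{Cn^3}$ and $\sin(g+\varphi)=(\sin g+\chi\Delta)/|e^{ig}+i\chi\Delta|$. The numerator equals $E\prod(x-x_k)$ on the middle half of $I$, and has modulus at least $e^{-Cn^3}$ elsewhere. This proves \eqref{eq:unfold}. By continuity, the signs $\sigma_k$ do not depend on the points $x_k\in J_k$.

Let $\sigma_I$ be the sum of the signs belonging to $I=[a,b]$. It is the signed number of crossings of $\pi\Z$ by $g+\varphi$. Hence $g(a)$ and $g(b)-\pi\sigma_I$ lie in the same component of $\R\setminus\pi\Z$. Define $\psi$ on $I$ so that $g+\psi$ interpolates linearly between these values, and put $\psi=0$ outside $\II$. By Lemma~\ref{lem:glue}, every point is $n^{14}$-expansive for $Ae^{\psi J}$.

This cocycle is continuous up to sign. After changes of sign it becomes a continuous cocycle on $\R/2\Z$, of degree $2d-\sum_I\sigma_I$. It is uniformly hyperbolic, so it has a continuous invariant real line field. Its degree is therefore zero (compare \cite[Lemma~6.2]{XX26}).
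\end{proof}

\section{A tangency of order \texorpdfstring{$m$}{m}}\label{sec:tan}

\begin{proposition}\label{prop:tangency}
Fix $\eps>0$ and an integer $p\ge1$. Along a sequence $N\to\infty$, there are smooth cocycles $B\to A$ in $C^{r_0}$, intervals $I_*$ of length $\varrho=e^{-N}$, smooth functions $\bar u,\bar s:I_*\to\R$, and integers $S_\pm\in[N^p,3N^p]$ with the following properties.
\begin{enumerate}
\item For $x\in I_*$, the matrix $B_{-S_-}(x)$ does not expand the direction $\bar u(x)$, and $B_{S_+}(x)$ does not expand the direction $\bar s(x)$.
\item The $C^m$ norms of $\bar u$ and $\bar s$ are at most $\varrho^{-\eps}$, and $\bar u-\bar s$ vanishes to order $m$ at the center of $I_*$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the objects of Section~\ref{sec:crit}, with $n\to\infty$. There are $\omega+d$ positive and $\omega-d$ negative signs. Since $\lfloor m/2\rfloor=\omega-d$ and $m\le2\omega$, we can number them so that
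\begin{equation}\label{eq:signs}
\sigma_{k+1}=-\sigma_k\qquad\text{for all odd }k<m .
\end{equation}

\medskip
\noindent{\it Step 1. Put the crossings on one orbit.}
Set
\[
N_0=\lceil y^{-2}\rceil,\qquad N_{k+1}=N_k^3,\qquad N=N_m^2,\qquad N_*=2N^p .
\]
Then $\log N_*\le Cn^5$. By (R3), choose integers $j_k$ with $j_k\alpha\in J_k$, where $j_k\in[N_k,2N_k]$ for $k\le m$ and $j_k\in[2N_*,3N_*]$ for $k>m$. Apply Proposition~\ref{prop:unfold} with $x_k=j_k\alpha$, and put $\widetilde A=Ae^{\varphi J}$.

Let $|x|\le N_*^{-3}$. Cut the orbit segment $\{x+j\alpha:|j|\le N_*\}$ at the times $j_1<\dots<j_m$. Let $Y_0(x),\dots,Y_m(x)$ be the products of $\widetilde A$ along the successive pieces. The Roth condition gives
\begin{equation}\label{eq:avoid}
\|x+j\alpha-x_k\|_\T\ge N_*^{-2}\qquad(|j|\le N_*,\ j\ne j_k).
\end{equation}
By \eqref{eq:unfold} and Lemma~\ref{lem:glue}, all pieces are $n^{14}$-hyperbolic. Define
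\[
g_k=u(Y_{k-1})-s(Y_k)\quad(1\le k\le m),\qquad \tau_k=\|Y_k\|^{-2}\quad(1\le k<m).
\]
Apply Lemma~\ref{lem:segment} with $n^{14}$ in place of $n$ and $N'=T$. The derivatives of $g_k$ up to order $r_0$ are at most $2e^{n^{42}}$. Modulo $\pi$, the function $g_k(x)$ is within $2e^{-n^{50}}$ of $(g+\varphi)(x_k+x)$. Since $r_0\ge2$, interpolation shows that the first derivatives are also close. For suitable lifts,
\begin{equation}\label{eq:data}
|g_k(0)|\le e^{-n^{49}},\qquad \sigma_kg_k'(0)\ge y^C,\qquad
e^{-CN_{k+1}}\le\tau_k(0)\le e^{-\sqrt{N_{k+1}}} .
\end{equation}
The derivatives of $\log\tau_k$ up to order $r_0$ are at most $e^{N_k}$.

\medskip
\noindent{\it Step 2. Transport the unstable direction.}
We will take $B=\widetilde Ae^{\psi J}$, where $\psi$ is supported in the $N_*^{-3}$-neighborhoods of $x_1,\dots,x_m$. By \eqref{eq:avoid}, this only inserts a rotation at each cut, and so replaces $g_k(x)$ by $g_k(x)+\psi(x_k+x)$. Call such a change \emph{small} if it adds a polynomial of degree at most $m$, with coefficients at most $e^{-n^6}$, multiplied by a standard cutoff equal to one for $|x|\le N_*^{-3}/2$. After boundedly many small changes, we still have $B\to A$ in $C^{r_0}$.

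Transport the direction $u(Y_0)$ forward from time $j_1$. Let $\vartheta_k$ be its angle, measured from $s(Y_k)$, just after the rotation at time $j_k$. The matrix $Y_k$ sends the direction $s(Y_k)+\vartheta$ to $u(Y_k)-\arctan(\tau_k\cot\vartheta)$. Thus $\vartheta_1=g_1$ and
\begin{equation}\label{eq:recursion}
\tan\vartheta_{k+1}=\frac{\tan g_{k+1}\tan\vartheta_k-\tau_k}{\tan\vartheta_k+\tau_k\tan g_{k+1}} .
\end{equation}
The transport involves at most $2N_k$ matrices, each bounded in $C^{r_0}$. The derivatives of $\vartheta_k$ up to order $r_0$ are therefore at most $e^{CN_k}$. Adding a function to $g_k$ adds the same function to $\vartheta_k$.

\medskip
\noindent{\it Step 3. Raise the order of tangency.}
We claim that, after small changes of $g_1,\dots,g_k$,
\begin{equation}\label{eq:order}
\tan\vartheta_k=a_kx^k+O(x^{k+1}),\qquad |a_k|\ge e^{-CN_k},\qquad \sigma_ka_k>0\ \text{ if $k$ is odd}.
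\end{equation}
For $k=1$, subtract $g_1(0)$ and use \eqref{eq:data}. Assume \eqref{eq:order} for some $k<m$, and put $a=g_{k+1}'(0)$. The equation
\[
b^{k+1}=-\frac{\tau_k(0)}{a\,a_k}
\]
has a real solution. This is clear for even $k$, and for odd $k$ it follows from \eqref{eq:signs}. Since $\sqrt{N_{k+1}}=N_k^{3/2}$, we have $e^{CN_k}|b|\le e^{-n^6}$ for any fixed $C$ and large $n$.

Add a small constant to $g_{k+1}$ so that $\Gamma=\tan g_{k+1}$ satisfies $\Gamma(0)=-ab$. Substitute $x=bX$, and write $\mathcal E$ for any function whose $m$-jet at $X=0$ is $O(e^{CN_k}|b|)$. Then
\[
\Gamma=ab(X-1+\mathcal E),\qquad \tau_k=-aa_kb^{k+1}(1+\mathcal E),\qquad
\frac{\tau_k}\Gamma=a_kb^k\Bigl(\frac1{1-X}+\mathcal E\Bigr).
\]
In the variable $x$, the $k$-jet of $\tau_k/\Gamma$ therefore differs from $a_kx^k$ by $O(e^{CN_k}|b|)$. A small change of $g_k$ makes the $k$-jets of $\tan\vartheta_k$ and $\tau_k/\Gamma$ equal. After this change,
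\[
\tan\vartheta_k=a_kb^k(1+X+\dots+X^k+\mathcal E).
\]
The numerator in \eqref{eq:recursion} now has vanishing $k$-jet and equals $aa_kb^{k+1}(X^{k+1}+\mathcal E)$. The denominator equals $a_kb^k(1+o(1))$ at $X=0$. Thus \eqref{eq:order} holds for $k+1$, with $a_{k+1}=ab^{-k}(1+o(1))$. If $k+1$ is odd, this coefficient has the sign $\sigma_{k+1}$, as required.

Finally, center $I_*$ at $x_m$ and put $S_\pm=N_*\mp j_m$. Let $\bar u$ be the transported direction just before the rotation at time $j_m$, and let $\bar s=s(Y_m)-\psi$. For suitable lifts, $\bar u-\bar s=\vartheta_m$. Since $e^{CN_m}\le\varrho^{-\eps}$, assertion (2) follows. The direction $\bar s$ is contracted by $B_{S_+}$. Along $\bar u$, the matrix $B_{-S_-}$ multiplies lengths by at most $\Lambda^{2N_m}\|Y_0\|^{-1}$. By \eqref{eq:segG}, applied with $n^{14}$ in place of $n$, we have $\log\|Y_0\|\ge N_*/(Cn^{28})-Cn^{28}$. Since $N_*\ge N_m^2$, this factor is less than one, which proves (1).
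\end{proof}

\section{Collapse of the exponent below the critical regularity}\label{sec:flat}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Choose $\eps>0$ with $r(1+5\eps)<m-\eps$. Apply Proposition~\ref{prop:tangency} with $p\ge15/\gamma$, where $\gamma$ comes from Proposition~\ref{prop:ldt}. In this proof we put $n=\lceil N^{2/\gamma}\rceil$, so that $S_\pm\ge n^7$. All limits are taken as $N\to\infty$.

\medskip
\noindent{\it Step 1. Choose two towers.}
By (R2), there are consecutive denominators $q<q'$ in $[\varrho^{-1-2\eps},\varrho^{-1-3\eps}]$. Up to finitely many points, $\T$ is the disjoint union of two towers of intervals, with heights $q',q$ and widths $\|q\alpha\|_\T,\|q'\alpha\|_\T$. Both widths lie in $[\varrho^{1+4\eps},\varrho^{1+2\eps}]$.

Consider either tower, with base $D$ and height $H$. By (R3), it has a floor $D'=D+j\alpha$ in the middle half of $I_*$ with $|j-H/2|\le\varrho^{-1-\eps}=o(H)$. For $x\in D'$, put
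\[
Y(x)=B_j(x-j\alpha),\qquad X(x)=B_{H-j}(x).
\]
Let $\mathcal G\subset D'$ be the set of points whose entire column is $n$-expansive for $B$. By Proposition~\ref{prop:ldt}, $|D'\setminus\mathcal G|\le He^{-N^2}=o(|D|)$.

On the $e^{-n^3}$-neighborhood $\mathcal G'$ of $\mathcal G$, Lemma~\ref{lem:segment} bounds the derivatives of $u(Y)$ and $s(X)$ by $e^{n^3}$. A direction that is not expanded by a matrix $R\in\SL(2,\R)$ lies within $C/\|R\|$ of $s(R)$. Proposition~\ref{prop:tangency}(1) and Lemma~\ref{lem:segment}(1),(2) therefore give, for suitable lifts,
\begin{equation}\label{eq:close}
|u(Y)-\bar u|+|s(X)-\bar s|\le C\exp(-n^{7/2})\qquad\text{on }\mathcal G' .
\end{equation}

\medskip
\noindent{\it Step 2. Flatten the tangency.}
Let $\chi_1$ be a cutoff supported in the interior of $D'$ and equal to one outside a subset of relative measure $\varrho^\eps$, with $\|\chi_1\|_{C^i}\le C\varrho^{-i(1+5\eps)}$ for $i\le m$. Let $\chi_2$ be a smooth function supported in $\mathcal G'$ and equal to one on $\mathcal G$, with $\|\chi_2\|_{C^m}\le e^{Cn^3}$ and $0\le\chi_2\le1$. Set
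\[
\varphi=\chi_1(\bar s-\bar u)+\chi_1\chi_2\bigl[(s(X)-\bar s)-(u(Y)-\bar u)\bigr].
\]
By Taylor's formula, the $i$-th derivative of $\bar s-\bar u$ is at most $C\varrho^{m-i-\eps}$ for $i\le m$. Interpolation bounds the $C^r$ norm of the first term by $C\varrho^{m-\eps-r(1+5\eps)}$. The second term has $C^m$ norm at most $e^{Cn^3}$, and its $C^0$ norm is bounded by \eqref{eq:close}. Since $r<m$, both terms tend to zero in $C^r$.

Carry out this construction in both towers, and let $\widehat B=Be^{\varphi J}$. Then $\widehat B\to A$ in $C^r$. The product of $\widehat B$ along the column through $x\in D'$ is $Xe^{\varphi J}Y$. On $\mathcal G\cap\{\chi_1=1\}$, the rotation sends $u(Y)$ exactly to $s(X)$, so
\[
\log\|Xe^{\varphi J}Y\|=\bigl|\log\|X\|-\log\|Y\|\bigr| .
\]
On the rest of $D'$, which has measure $o(1/H)$, the left side is at most $CH$. Decomposing orbits into columns and applying the ergodic theorem, we find
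\begin{equation}\label{eq:final}
L(\widehat B)\le\sum_{\text{towers}}\int_{D'}\bigl|\log\|X\|-\log\|Y\|\bigr|\,dx+o(1).
\end{equation}

\medskip
\noindent{\it Step 3. Compare the two halves of a column.}
For $l\in\{j,H-j\}$, put $e_l(x)=\bigl|l^{-1}\log\|B_l(x)\|-L(A)\bigr|$. By the uniform subadditive ergodic theorem \cite{Fu97}, $k^{-1}\sup_x\log\|A_k(x)\|\to L(A)$. Since $B\to A$ uniformly, subadditivity gives $l^{-1}\log\|B_l\|\le L(A)+o(1)$ on $\T$. The mean of this function is at least $L(B)$, which tends to $L(A)$ by part~(1) of the theorem. Hence $\int_\T e_l\to0$.

Also, $|e_l(x+i\alpha)-e_l(x)|\le Ci/l$ for $i\ge0$. For fixed $\delta\in(0,1/4)$, the first $\lceil\delta H\rceil$ translates of $D$ are disjoint. Averaging over them gives
\[
H\int_De_l\le\delta^{-1}\int_\T e_l+C\delta ,
\]
and the same holds for $D'$. Thus $H\int_De_j\to0$ and $H\int_{D'}e_{H-j}\to0$. Since $|H-2j|=o(H)$ and $H|D|\le1$, the right side of \eqref{eq:final} tends to zero.

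Finally, $\widehat B$ is smooth, so it is a $C^r$ limit of analytic cocycles. By upper semicontinuity, these can be chosen with exponent at most $L(\widehat B)+1/N$.
\end{proof}

Corollary~\ref{cor:bm} follows at once. Indeed, $m=0$ exactly for uniformly hyperbolic cocycles, $m=1$ exactly for premonotonic ones, and $m$ is odd whenever $d\ne0$.

\section{Schr\"odinger cocycles}\label{sec:schr}

To pass from general perturbations to potentials, we use the projection argument of Avila, Bochi, and Damanik \cite{ABD09}, which we recall.

\begin{proof}[Proof of Corollary~\ref{cor:schr}]
The cocycle $A=S(E-V)$ has degree zero, so the first assertion follows from Theorem~\ref{thm:main}(1). In the second, $\omega\ge1$ and $V$ is not constant. Choose a closed interval $I$ such that $I$, $I+\alpha$, and $I+2\alpha$ are disjoint and $V\ne E$ on $I+\alpha$. Let $B$ be smooth and $C^r$-close to $A$.

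Every point has a neighborhood $O$ and a time $j\ge1$ such that $O,\dots,O+j\alpha$ are disjoint and $O+j\alpha\subset I$. Take a cutoff $\chi$ supported in $O$ and equal to one near the point. On $O$, replace $B$ by $A\exp((1-\chi)\log(A^{-1}B))$. Then correct it on $O+j\alpha$ so that $B_{j+1}$ is unchanged on $O$. This is a conjugacy, so it preserves $L$. After finitely many such steps, chosen independently of $B$, we have $B=A$ outside $I$.

The product $S(t_3)S(t_2)S(t_1)$ has $-t_2$, $t_1t_2-1$, and $1-t_2t_3$ among its entries. It therefore defines a local diffeomorphism from $\{t_2\ne0\}\subset\R^3$ to $\SL(2,\R)$. We can thus change $V$ on the three intervals so that the three-step product over $I$ equals $B_3$. The resulting smooth potential has exponent $L(B)$ at $E$, and tends to $V$ in $C^r$ as $B\to A$. Theorem~\ref{thm:main}(2), trigonometric approximation, and upper semicontinuity complete the proof.
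\end{proof}

\begin{remark}
Theorem~\ref{thm:main} makes no assertion at $r=m$. Its second part produces exponents tending to zero, which are not claimed to vanish. The full strength of the Roth condition enters through (R2) and (R3), and we do not know whether \eqref{eq:m} remains the threshold for every Diophantine frequency.
\end{remark}

\begin{thebibliography}{LWWZ26}

\bibitem[Av15]{Av15} A.~Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. \textbf{215} (2015), 1--54.

\bibitem[ABD09]{ABD09} A.~Avila, J.~Bochi, and D.~Damanik, \emph{Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts}, Duke Math. J. \textbf{146} (2009), 253--280.

\bibitem[AK15]{AK15} A.~Avila and R.~Krikorian, \emph{Monotonic cocycles}, Invent. Math. \textbf{202} (2015), 271--331.

\bibitem[Bo02]{Bo02} J.~Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

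\bibitem[BJ02]{BJ02} J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. \textbf{108} (2002), 1203--1218.

\bibitem[DLLS00]{DLLS00} A.~Dijksma, H.~Langer, A.~Luger, and Yu.~Shondin, \emph{A factorization result for generalized Nevanlinna functions of the class $N_\kappa$}, Integral Equations Operator Theory \textbf{36} (2000), 121--125.

\bibitem[Fu97]{Fu97} A.~Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997), 797--815.

\bibitem[GWYZ21]{GWYZ21} L.~Ge, Y.~Wang, J.~You, and X.~Zhao, \emph{Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schr\"odinger cocycles}, arXiv:2102.05175.

\bibitem[GS08]{GS08} M.~Goldstein and W.~Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues}, Geom. Funct. Anal. \textbf{18} (2008), 755--869.

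\bibitem[HS26]{HS26} R.~Han and W.~Schlag, \emph{Avila's acceleration via zeros of determinants and applications to Schr\"odinger cocycles}, arXiv:2212.05988.

\bibitem[JKS09]{JKS09} S.~Jitomirskaya, D.~Koslover, and M.~Schulteis, \emph{Continuity of the Lyapunov exponent for analytic quasiperiodic cocycles}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1881--1905.

\bibitem[Kl05]{Kl05} S.~Klein, \emph{Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function}, J. Funct. Anal. \textbf{218} (2005), 255--292.

\bibitem[LWWZ26]{LWWZ26} X.~Li, D.~Wang, Z.~Wang, and Q.~Zhou, \emph{Acceleration and gap collapse: effective dispersion in quasiperiodic Schr\"odinger operators}, arXiv:2611.35528.

\bibitem[LTY25]{LTY25} J.~Liang, K.~Tao, and J.~You, \emph{Discontinuity of Lyapunov exponent in spaces of quasiperiodic cocycles: smoothness vs arithmetic}, arXiv:2510.24041.

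\bibitem[LWX26]{LWX26} J.~Liang, Y.~Wang, and J.~Xu, \emph{Positive-measure acceleration strata for prevalent perturbations of $N$-fold pullbacks of supercritical almost Mathieu potentials}, arXiv:2610.05243.

\bibitem[SS74]{SS74} R.~Sacker and G.~Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations \textbf{15} (1974), 429--458.

\bibitem[WY13]{WY13} Y.~Wang and J.~You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. \textbf{162} (2013), 2363--2412.

\bibitem[WY15]{WY15} Y.~Wang and J.~You, \emph{Quasi-periodic Schr\"odinger cocycles with positive Lyapunov exponent are not open in the smooth topology}, arXiv:1501.05380.

\bibitem[WZ15]{WZ15} Y.~Wang and Z.~Zhang, \emph{Uniform positivity and continuity of Lyapunov exponents for a class of $C^2$ quasiperiodic Schr\"odinger cocycles}, J. Funct. Anal. \textbf{268} (2015), 2525--2585.

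\bibitem[XX26]{XX26} X.~Xia and J.~Xu, \emph{Minimal acceleration and the topology of premonotonic cocycles}, arXiv:2610.37479.

\bibitem[XZ26]{XZ26} J.~Xu and S.~Zhang, \emph{Energy discontinuity of the Lyapunov exponent for quasiperiodic Schr\"odinger operators with Gevrey potentials}, arXiv:2610.32623.

\bibitem[YY26]{YY26} J.~Ye and J.~You, \emph{Sharpness of the acceleration-dependent H\"older exponent for the integrated density of states}, arXiv:2611.15014.

\bibitem[Yo97]{Yo97} L.-S.~Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 483--504.

\end{thebibliography}

\end{document}
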